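\documentclass{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{maincorol}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1 (#2).}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Non-radiative equivariant wave maps]{Non-radiative equivariant wave maps and soliton resolution beyond the co-rotational class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A wave map is \emph{non-radiative} if its energy outside every wave cone tends to zero in both time directions. We prove that non-radiative, finite energy, $k$-equivariant wave maps from $\RR^{1+2}$ to $\Sp^2$ are stationary, for every $k\geq1$. The co-rotational ansatz is not assumed, so that bubbles are free to rotate.

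It follows that collisions of bubbles are inelastic, whatever their number. We also deduce the soliton resolution for all times in the full equivariant class, and a bound on the number of collisions that depends only on $k$ and the energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Consider the energy-critical wave map equation
\begin{equation}\label{WM}
\partial_t^2U-\Delta U=\big(|\nabla U|^2-|\partial_tU|^2\big)U,\qquad U:\RR^{1+2}\to\Sp^2\subset\RR^3 .
\end{equation}
Fix an integer $k\geq1$, and let $\Rot_\theta$ be the rotation of angle $\theta$ around $\mathbf e_3=(0,0,1)$. The map $U$ is \emph{$k$-equivariant} if $U(t,re^{i\theta})=\Rot_{k\theta}u(t,r)$. Writing $u=(v,u_3)$ with $v\in\RR^2$, equation \eqref{WM} becomes
\begin{equation}\label{EWM}
u_{tt}-u_{rr}-\frac1ru_r+\frac{k^2}{r^2}(v,0)=\big(|u_r|^2-|u_t|^2+V\big)u,\qquad V:=\frac{k^2|v|^2}{r^2}.
\end{equation}
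The energy of $\vec u=(u,u_t)$ is
$$E(\vec u)=\int_0^\infty e\,r\,dr=\tfrac12\|\vec u\|_{\HHH}^2,\qquad e:=\tfrac12\big(|u_t|^2+|u_r|^2+V\big).$$
This formula defines a seminorm $\|\cdot\|_\HHH$ on pairs of $\RR^3$-valued functions, which does not see the addition to $u$ of a constant multiple of $\mathbf e_3$. The equation and the energy are invariant under the scaling $u(t/\lambda,r/\lambda)$ and under the rotations $\Rot_\theta$. Let
$$Q:=(\sin q,0,\cos q),\qquad q(r):=2\arctan r^k,\qquad E(Q,0)=2k.$$
The finite energy stationary solutions are the two poles and the \emph{bubbles}:
$$\Sigma:=\{\pm\mathbf e_3\}\cup\big\{\pm\Rot_\theta Q(\cdot/\lambda)\;:\;\theta\in\RR,\ \lambda>0\big\}.$$
Maps of the form $u=(\sin\psi,0,\cos\psi)$ will be called \emph{co-rotational}. They form an invariant subclass, on which \eqref{EWM} is a scalar equation for $\psi$ with no derivative in the nonlinearity. Most of the literature on equivariant wave maps concerns this subclass.

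\begin{defi}
A \emph{solution} on an open interval $I$ is a map $u\in H^1_\loc(I\times(0,\infty);\Sp^2)$ that satisfies \eqref{EWM} in the sense of distributions on $I\times(0,\infty)$, with $E(\vec u(t))$ essentially bounded. It is \emph{regular} if $\vec u$ is continuous for $\|\cdot\|_\HHH$ and $E(\vec u(t))$ is constant.
\end{defi}

Smooth finite energy equivariant wave maps are regular on their interval of existence, and so are the co-rotational solutions given by the Cauchy theory in the energy space (see \cite{ShSt}).

The \emph{soliton resolution conjecture} states that a regular solution splits asymptotically into decoupled bubbles and radiation. The following cases are known.
\begin{itemize}
\item For co-rotational maps, it was proved along a sequence of times in \cite{CKLS,Cote,JiKe}. It was then proved for all times by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} when $k=1$, and by Jendrej and Lawrie \cite{JL25} for every $k$.
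\item Without symmetry, bubbling and the quantization of the time-like energy hold along a sequence of times \cite{StTa,Gr}, and blow-up with energy close to that of one bubble is described in \cite{DJKM}.
\end{itemize}
To our knowledge, the resolution for all times is open for large solutions of \eqref{EWM} that are not co-rotational. The proof of \cite{JL25} analyzes the differential equations satisfied by the scales of neighboring bubbles. For \eqref{EWM}, these equations also involve the relative angles of the bubbles.

A second open problem is whether bubbles can collide \emph{elastically}. Multi-bubbles with no radiation in one time direction exist \cite{Je}; see also \cite{HK,KP} for recent constructions of towers of bubbles. Can there be no radiation in both directions? In the co-rotational class the answer is negative for two bubbles \cite{JL18,Ro}, and for $k=1$ \cite{DKMM}. It is also negative for the radial energy-critical wave equation in odd dimensions \cite{DKM23} and in dimension six \cite{CDKM6}. The argument of \cite{JL25} bypasses the question, and we know of no result for general $k$ and three or more bubbles, even for co-rotational maps.

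We solve both problems by means of the following rigidity theorem.

\begin{theo}\label{T:rigid}
Let $k\geq1$ and let $u$ be a solution on $\RR$ which is \emph{non-radiative}:
\begin{equation}\label{nonrad}
\forall A>0,\qquad\sum_\pm\lim_{t\to\pm\infty}\int_{|t|-A}^{\infty}e(t,r)\,r\,dr=0 .
\end{equation}
Then $u$ is independent of time and belongs to $\Sigma$.
\end{theo}

No regularity, conservation of energy or closeness to a multi-bubble is assumed. This allows us to apply the theorem to weak limits.

\begin{theo}\label{T:res}
Let $k\geq1$ and let $u$ be a regular solution on $(T_-,T_+)$. Set $\tau(t)=t$ if $T_+=\infty$, and $\tau(t)=T_+-t$ otherwise. There exist an integer $N\geq0$, a sign $\iota$, scales $\lambda_j(t)>0$, angles $\theta_j(t)$ and a radiation term $\vec u^*(t)$ such that, with $\lambda_{N+1}:=\tau$,
\begin{equation}\label{resolution}
\Big\|\vec u(t)-\vec u^*(t)-\sum_{j=1}^N\Big((-1)^j\iota\,\Rot_{\theta_j(t)}Q\big(\tfrac{\cdot}{\lambda_j(t)}\big),0\Big)\Big\|_\HHH+\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\underset{t\to T_+}{\longrightarrow}0 .
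\end{equation}
If $T_+<\infty$, $\vec u^*$ is the weak limit of $\vec u(t)$ at $T_+$. If $T_+=\infty$, $u^*=(v_L,0)$, where $v_L$ is a finite energy solution of
\begin{equation}\label{LW}
\LLL v_L=0,\qquad\LLL:=\partial_t^2-\partial_r^2-\frac1r\partial_r+\frac{k^2}{r^2}.
\end{equation}
In both cases $E(\vec u)=2kN+\frac12\|\vec u^*\|^2_\HHH$.
\end{theo}

We do not claim that the angles $\theta_j(t)$ converge. The same theorem holds at $T_-$. We say that $u$ is a \emph{pure $N$-bubble} at $T_\pm$ if the corresponding radiation term satisfies $\|\vec u^*\|_\HHH=0$.

\begin{maincorol}\label{C:inel}
A regular solution which is pure at both $T_-$ and $T_+$ is stationary. A nonstationary regular solution which is a pure $N$-bubble at $T_-$ has at most $N-1$ bubbles at $T_+$.
\end{maincorol}

Inelasticity also holds in a uniform way. For a solution on $\RR$, the limits
\begin{equation}\label{defg}
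g_\pm(\sigma):=\lim_{r\to\infty}r^{1/2}\,|u_t\mp u_r|(\sigma\pm r,r)
\end{equation}
exist for almost every $\sigma$, and $g_\pm^2/4$ is the density of radiated energy (Lemma \ref{L:rad}). Say that the point $(t,r)$ is \emph{$\eta$-stationary} if there is $\omega\in\Sigma$ such that $|u(s,\rho)-\omega(\rho)|\leq\eta$ whenever $|s-t|\leq r/\eta$ and $\eta r\leq\rho\leq r/\eta$.

\begin{theo}\label{T:quant}
Let $k\geq1$, $E_0>0$ and $\eta\in(0,1)$. There exist $\delta,L,J>0$, depending only on $k,E_0,\eta$, such that every solution on $\RR$ with energy at most $E_0$ has the following properties.
\begin{enumerate}
\item If $(t,r)$ is not $\eta$-stationary, then $\int_{t-Lr}^{t+Lr}(g_+^2+g_-^2)\,d\sigma\geq\delta$.
\item At most $J$ of the cells $[i2^l,(i+1)2^l)\times[2^l,2^{l+1})$, $i,l\in\mathbb Z$, contain a point which is not $\eta$-stationary.
\end{enumerate}
\end{theo}

Our strategy comes from the work of Duyckaerts, Kenig and Merle \cite{DKM20} on the wave equation linearized at the ground state in odd dimensions. They first classify the non-radiative solutions, starting from spatial infinity and removing finitely many explicit solutions that are polynomial in time (see also \cite{KLLS}). They then turn this classification into an inequality by compactness. We use this scheme twice: for $\LLL$ (Proposition \ref{P:lin}), and for the nonlinear equation (Theorem \ref{T:quant}).

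Two changes are needed. First, $\LLL$ is conjugate to the radial wave operator in the even dimension $2k+2$, where the exterior energy inequality used in \cite{DKM20} fails \cite{CKS}. We replace it by a pointwise estimate. It shows that, apart from a tail $b/r$ with $b$ \emph{independent of time}, a non-radiative solution decays like $(\Lambda/r)^2$, where $\Lambda$ is its outer scale. It also shows that $\Lambda$ grows at most like $|t|^{k/(k+1)}$. The behavior at spatial infinity of a fixed non-radiative solution was studied in \cite{CDKMcl}; what matters here is uniformity in time. Second, we never linearize at a bubble. The decay makes the moment of inertia $\int r^2e\,r\,dr$ usable. We show that its square root, which is of size $\Lambda$, is convex at large scales, and this is incompatible with sublinear growth. This step is modeled on the Lagrange--Jacobi identity and Sundman's inequality in celestial mechanics.

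We borrow three other tools: integration along null lines, as in Christodoulou and Tahvildar-Zadeh \cite{CT}; similarity variables and the comparison of neutral and non-neutral modes, as in Merle and Zaag \cite{MZ98,MZ07}; and a second virial identity to exclude energy between bubbles, as in Jia and Kenig \cite{JiKe}.

The paper is organized as follows. Section \ref{S:prelim} contains preliminaries. In Section \ref{S:red} we derive a compactness statement and Theorem \ref{T:quant} from Theorem \ref{T:rigid}. Section \ref{S:rigid}, which relies only on Section \ref{S:prelim}, proves Theorem \ref{T:rigid}. Theorem \ref{T:res} and Corollary \ref{C:inel} are proved in Section \ref{S:res}.

\section{Preliminaries}\label{S:prelim}
We denote $\partial_\pm=\partial_t\pm\partial_r$, $\nabla=(\partial_t,\partial_r)$ and
$$X_\pm:=r^{1/2}\partial_\pm u,\qquad m:=r\,u_t\cdot u_r,\qquad\EEE(t,r):=\int_r^\infty e(t,\rho)\,\rho\,d\rho .$$
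Thus $re=\frac14(|X_+|^2+|X_-|^2)+\frac12rV$ and $m=\frac14(|X_+|^2-|X_-|^2)$. We fix a smooth function $\chi:\RR\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Constants $C$ depend only on $k$ unless stated otherwise.

\subsection{Transport equations and conservation laws}
Let $u$ be a solution. The bounds on $u_t,u_r$ in $L^\infty_tL^2_{\loc}$ imply that $u$ is continuous. On compact sets, its modulus of continuity depends only on the energy bound. Equation \eqref{EWM} can be written
\begin{equation}\label{transport}
\partial_\mp X_\pm=-(X_\pm\cdot\partial_\mp u)\,u+S_\pm,\qquad S_\pm:=\mp\frac{X_\mp}{2r}-\frac{k^2}{r^{3/2}}\big((v,0)-|v|^2u\big).
\end{equation}
The right-hand side is in $L^1_\loc$, so $X_\pm$ is absolutely continuous on almost every integral line of $\partial_\mp$. Since $X_\pm\cdot u=0$, we have on these lines
\begin{gather}
\big|\partial_\mp|X_\pm|\big|\leq|S_\pm|\leq\frac{|X_\mp|}{2r}+\frac{k^2|v|}{r^{3/2}},\label{modulus}\\
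\partial_\mp|X_\pm|^2=\mp\big(|u_t|^2-|u_r|^2\big)-\frac{k^2}r\partial_\pm|v|^2 .\label{square}
\end{gather}
By \eqref{transport} and \eqref{square}, $X_\pm$ and $|X_\pm|^2$ are continuous in time with values in $L^1_\loc(0,\infty)$. Hence $\vec u$ is continuous with values in $H^1_\loc\times L^2_\loc$. For the same reason it has a limit in this space at any finite endpoint of $I$.

The sum and the difference of the two identities \eqref{square} are the local conservation laws of energy and momentum. If $\zeta\in C_c^\infty([0,\infty))$ and $\zeta(0)=0$, they give
\begin{align}
\frac d{dt}\int\zeta\,e\,r\,dr&=-\int\zeta'm\,dr,\label{en}\\
\frac d{dt}\int\zeta\,m\,dr&=-\frac12\int\Big[\zeta'\big(|u_t|^2+|u_r|^2-V\big)+\frac\zeta r\big(|u_t|^2-|u_r|^2+V\big)\Big]r\,dr.\label{mom}
\end{align}
Indeed, cutting off $\zeta$ near the origin at scale $\delta$ produces errors bounded by a multiple of the energy in $\{r<2\delta\}$. These tend to zero in $L^1_\loc(dt)$ by dominated convergence.

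The local energy law also yields, for $t<t'$ and almost every $r>0$,
\begin{equation}\label{flux}
\EEE(t',r+t'-t)+\frac12\int_r^{r+t'-t}\Big(|X_+|^2+\frac{k^2|v|^2}\rho\Big)(t+\rho-r,\rho)\,d\rho=\EEE(t,r),
\end{equation}
and the time-reversed identity, with $X_-$. In particular
\begin{equation}\label{fsp}
\EEE(t',r')\leq\EEE(t,r)\quad\text{whenever}\quad r'\geq r+|t'-t|,
\end{equation}
and $\EEE$ is continuous. Finally, $|\nabla u_3|\leq|v||\nabla u|$ and $|v(t,r)|^2\leq2\int_r^\infty|v||v_r|\leq C\EEE(t,r)$. It follows that a finite energy map tends to a pole as $r\to0$, and also as $r\to\infty$.

\subsection{Radiation}
\begin{lemma}\label{L:rad}
Let $u$ be a solution on $\RR$ with energy at most $E_0$. The limits \eqref{defg} exist almost everywhere, and $\|g_\pm\|_{L^2}^2\leq4E_0$. For all $t$ and almost all $r$,
\begin{equation}\label{pointwise}
\big|\,|X_\mp(t,r)|-g_\pm(t\mp r)\big|\leq Cr^{-1/2}\EEE(t,r)^{1/2}.
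\end{equation}
Moreover $\EEE(t,t-A)\to\frac14\int_{-\infty}^Ag_+^2$ as $t\to+\infty$, and symmetrically in the past. In particular, \eqref{nonrad} holds if and only if $g_+=g_-=0$.
\end{lemma}
\begin{proof}
By \eqref{modulus}, \eqref{flux} and the Cauchy--Schwarz inequality, the integral of $|S_-|$ on the future outgoing ray from $(t,r)$ is at most $Cr^{-1/2}\EEE(t,r)^{1/2}$. This gives the existence of $g_+$ and \eqref{pointwise}. The case of $g_-$ follows by time reversal, and the $L^2$ bounds follow from Fatou's lemma.

Let $t\to+\infty$. On the interval $t-A<r<t+A'$, \eqref{pointwise} shows that $|X_-|-g_+(t-r)$ and $X_+$ tend to zero in $L^2(dr)$. So does $r^{-1/2}v$, since $|v|\leq1$. The remaining energy is at most $\EEE(0,A')$, which is small for large $A'$.
\end{proof}

\subsection{Stationary solutions, weak continuation and free waves}\label{SS:known}
A stationary solution is smooth on $(0,\infty)$. The quantities $r^2|u_r|^2-k^2|v|^2$ and $r\,v\wedge v_r$ are constant, hence zero since the energy is finite. If $v$ vanishes at a point, so does $u_r$, and $u$ is a pole. Otherwise the direction of $v$ is constant, and the polar angle of $u$ solves $r\psi'=\pm k\sin\psi$. Thus $u\in\Sigma$.

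We will use two classical results. The first is due to Shatah \cite{Sh} (see also \cite{ShSt}). For finite energy data $(U_0,U_1)$ with $|U_0|=1$ and $U_0\cdot U_1=0$, equation \eqref{WM} has a global weak solution whose energy is at most that of the data. It is a limit of solutions of $(\partial_t^2-\Delta)U+n(|U|^2-1)U=0$. These are unique, so that equivariance is preserved. Applying this at the finite endpoints of $I$, we see that \emph{every solution on $I$ extends to a solution on $\RR$}.

The second is the surjectivity of Friedlander's radiation field \cite{Fr}. We apply the version of \cite{DKM19} to the radial function $r^{-k}v_L$ on $\RR^{2k+2}$. For every $G\in L^2(\RR;\RR^2)$ there is a finite energy solution $v_L$ of \eqref{LW} such that, as $t\to+\infty$,
\begin{equation}\label{Friedlander}
\big\|r^{1/2}\partial_-v_L-G(t-r)\big\|_{L^2(dr)}+\big\|r^{1/2}\partial_+v_L\big\|_{L^2(dr)}+\big\|r^{-1/2}v_L\big\|_{L^2(dr)}\longrightarrow0 .
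\end{equation}

\section{Reduction to the rigidity theorem}\label{S:red}
In this section we assume Theorem \ref{T:rigid}.

\subsection{Compactness}
\begin{prop}\label{P:compact}
Let $u_n$ be solutions on $\RR$ with uniformly bounded energy, such that $g_{n,\pm}\to0$ in $L^1_\loc(\RR)$. After extraction, there is $\omega\in\Sigma$ such that $u_n\to\omega$ locally uniformly on $\RR\times(0,\infty)$ and
\begin{equation}\label{defect}
|X_{n,\mp}(0,r)|^2-g_{n,\pm}(\mp r)^2\longrightarrow r|\omega_r|^2\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
If $g_{n,\pm}\to0$ in $L^2_\loc$, then $\vec u_n(0)\to(\omega,0)$ in $(H^1_\loc\times L^2_\loc)(0,\infty)$.
\end{prop}
\begin{proof}
\step1{The limit is stationary}
After extraction, $u_n$ converges to a map $\omega(t,r)$ of bounded energy, locally uniformly and weakly in $H^1_\loc$. By \eqref{EWM}, $\partial_-\partial_+u_n$ is bounded in $L^1_\loc$. Testing it against $\varphi\,(u_n-\omega)$, with $\varphi\in C_c^\infty$, gives $\iint\varphi\,\partial_+u_n\cdot\partial_-(u_n-\omega)\to0$. Therefore
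\begin{equation}\label{nullform}
|\partial_tu_n|^2-|\partial_ru_n|^2\longrightarrow|\omega_t|^2-|\omega_r|^2
\end{equation}
in the sense of distributions. These functions are bounded in $L^1_\loc$, so the convergence holds in the sense of measures. Hence $\omega$ is a solution.

Passing to the limit in \eqref{pointwise}, we find $r^{1/2}|\partial_\pm\omega|\lesssim r^{-1/2}$. Thus $\omega$ is non-radiative by Lemma \ref{L:rad}, and $\omega\in\Sigma$ by Theorem \ref{T:rigid}.

\step2{Convergence of the energy}
Let $\varphi\in C_c^\infty(0,\infty)$ and $L\geq1$. By \eqref{pointwise} at time $L$, uniformly in $n$,
\begin{multline*}
\int\varphi(r)\big(|X_{n,-}(0,r)|^2-g_{n,+}(-r)^2\big)\,dr\\
=-\int_0^L\!\!\int\varphi(r-t)\,\partial_+|X_{n,-}|^2\,dr\,dt+O(L^{-1/2}).
\end{multline*}
The same identity holds for $\omega$. By \eqref{square} and \eqref{nullform}, the double integral converges to the corresponding one for $\omega$. The sharp cut-off in time is harmless, because the integrand is bounded in $L^\infty_tL^1_r$. Letting $L\to\infty$ proves \eqref{defect} for $X_-$, and the proof for $X_+$ is symmetric.

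If $g_{n,\pm}\to0$ in $L^2_\loc$, then $(|\partial_tu_n|^2+|\partial_ru_n|^2)(0)\to|\omega_r|^2$ in $\mathcal D'$. Since $\partial_ru_n(0)\rightharpoonup\omega_r$ in $L^2_\loc$, the last assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:quant}}
Let $g=g_++g_-$. The solution $u(t_0+r_0\,\cdot,r_0\,\cdot)$ has radiation $r_0^{1/2}g_\pm(t_0+r_0\,\cdot)$. By Proposition \ref{P:compact} and a contradiction argument, there are $L\geq1$ and $\delta_0>0$, depending only on $k,E_0,\eta$, such that
\begin{equation}\label{L1bound}
\int_{t-Lr}^{t+Lr}g\,d\sigma\geq\delta_0r^{1/2}\quad\text{if $(t,r)$ is not $\eta$-stationary.}
\end{equation}
The Cauchy--Schwarz inequality gives (1).

Let $a=\delta_0/(8L)$ and $A=64E_0/\delta_0$, and recall that $\|g\|_{L^2}^2\leq16E_0$. Each of the sets $\{r^{1/2}g<a\}$ and $\{r^{1/2}g>A\}$ contributes at most $\delta_0r^{1/2}/4$ to the integral in \eqref{L1bound}. Hence
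$$\int_{B(t,r)}g^2\geq\frac{\delta_0^2}{8L},\qquad B(t,r):=\big\{\sigma:|\sigma-t|\leq Lr,\ a\leq r^{1/2}g(\sigma)\leq A\big\}.$$
Choose one point which is not $\eta$-stationary in each cell that contains one. A given $\sigma$ belongs to $B(t,r)$ for at most $CL\log(2+A/a)$ of the chosen points. Summing over these points proves (2).\qed

\section{Proof of the rigidity theorem}\label{S:rigid}
The first two subsections concern the linear operator $\LLL$ in the regions
$$\Gamma(t_0,R):=\{(t,r):r\geq R,\ |t-t_0|\leq r\}.$$
Note that the two null rays that go from a point of $\Gamma(t_0,R)$ to $r=\infty$ remain in $\Gamma(t_0,R)$. The next two subsections give the decay of non-radiative solutions and a bound on their outer scale. The last one contains the convexity argument.

\subsection{Explicit solutions of the linear equation}
Let $w$ be locally Lipschitz on $\Gamma(t_0,R)$, with $r^2\LLL w=f\in L^\infty_\loc$. Write $w(t,r)=h(x,y)$, where $x=\log r$ and $y=(t-t_0)/r\in[-1,1]$. For every $j$, the equation is equivalent to
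\begin{equation}\label{selfsim}
(\partial_x+j)\big(h_x-2yh_y-jh\big)=K_jh-f,
\end{equation}
where
$$K_j:=(1-y^2)\partial_y^2-(2j+1)y\partial_y+k^2-j^2=\mu_j^{-1}\partial_y\big(\mu_{j+1}\partial_y\big)+k^2-j^2$$
and $\mu_j:=(1-y^2)^{j-1/2}$. For $0\leq j\leq k$, let $P_j$ be the orthonormal polynomial of degree $k-j$ for the weight $\mu_j$. This is a Gegenbauer polynomial (a Chebyshev polynomial if $j=0$), and $K_jP_j=0$. Consequently
$$Z_j(t,r):=r^{-j}P_j(t/r),\qquad0\leq j\leq k,$$
solves $\LLL Z_j=0$. It is a polynomial in $t$, whose leading term is a nonzero multiple of $t^{k-j}r^{-k}$. Define $c=(c_0,\dots,c_k)$ by
$$c_j(x):=-\frac1{2k}\int_{-1}^1\big(h_x-2yh_y-jh\big)P_j\,\mu_j\,dy .$$
We test \eqref{selfsim} against $P_j\mu_j$. There is no boundary term, since $\mu_{j+1}(\pm1)=0$ and $h$ is Lipschitz. We obtain that $c_j$ has a locally Lipschitz representative, which satisfies
\begin{equation}\label{ODE}
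c_j'+jc_j=\frac1{2k}\int_{-1}^1fP_j\,\mu_j\,dy .
\end{equation}

Suppose that $w=Z_i(t-t_0,r)$. Then $c_j$ is a multiple of $e^{-ix}$, so it vanishes for $j\neq i$ by \eqref{ODE}. Moreover $c_i=e^{-ix}$, because $yP_i'-(k-i)P_i$ has degree less than $k-i$.

\subsection{A linear estimate}
We use the norms
$$[f]_R:=\esssup_{\Gamma(t_0,R)}\,(R/r)^{1/4}|f|,\qquad\|w\|_R:=\big[\,|w|+r|\nabla w|\,\big]_R .$$

\begin{prop}\label{P:lin}
Let $w$ and $f$ be as above, with $\|w\|_R+[f]_R<\infty$. Then
$$\Big\|w-\sum_{j=0}^kc_j(\log R)\,Z_j\Big(\frac{t-t_0}R,\frac rR\Big)\Big\|_R\leq C[f]_R .$$
\end{prop}
\begin{proof}
We may assume $t_0=0$ and $R=1$.

\step1{Gradient bound}
Let $W=r^{1/2}w$ and $\kappa=k^2-\frac14$. Then $\partial_+\partial_-W=r^{-3/2}(f-\kappa w)$, and $|\nabla W|=O(r^{-1/4})$. Integrating from infinity along null rays, we get almost everywhere
\begin{equation}\label{rays}
\partial_\pm W(t,r)=\pm\int_r^\infty\rho^{-3/2}(f-\kappa w)\big(t\mp(\rho-r),\rho\big)\,d\rho .
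\end{equation}
It follows that
\begin{equation}\label{gradient}
\|w\|_1\leq C\big([w]_1+[f]_1\big).
\end{equation}

\step2{Uniqueness}
We show that if $f=0$, then $w$ is a linear combination of the $Z_j$. Differentiating \eqref{rays} in $t$, we see by induction that $W_l:=\partial_t^lW$ is continuous in $\{|t|<r\}$, satisfies \eqref{rays} with integrand $-\kappa\rho^{-2}W_l$, and that $M_l:=\sup r^{l-3/4}|W_l|$ is finite. Thus
$$|\partial_rW_l|\leq\frac{\kappa M_l}{l+1/4}\,r^{-l-1/4}.$$
For $l\geq1$ we integrate once more from $r=\infty$, and obtain
$$M_l\leq\frac{\kappa M_l}{(l+1/4)(l-3/4)}.$$
Hence $M_l=0$ for large $l$, and $w$ is a polynomial in $t$.

Suppose $w\neq0$ and let $t^dw_d(r)$ be its leading term. Then $\LLL w_d=0$ and $w_d=O(r^{1/4-d})$. Thus $w_d$ is a nonzero multiple of $r^{-k}$, and $d\leq k$. Subtracting a multiple of $Z_{k-d}$ lowers the degree, and we conclude by induction on $d$.

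\step3{Compactness}
Subtracting a combination of the $Z_j$, we may assume $c(0)=0$. By \eqref{gradient}, it suffices to prove $[w]_1\leq C[f]_1$. If this fails, there are $w_n,f_n$ with $[w_n]_1=1$ and $[f_n]_1\to0$, whose coefficients $c^n$ vanish at $x=0$. By \eqref{ODE}, $e^{-x/4}|c^n(x)|\to0$ uniformly in $x\geq0$.

Choose a point $(t_n,r_n)\in\Gamma(0,1)$ at which $r^{-1/4}|w_n|\geq\frac12$, and replace $w_n$ by $r_n^{-1/4}w_n(r_n\cdot,r_n\cdot)$. We still have $[w_n]_1\leq1$ and $[f_n]_1\to0$, and $c^n\to0$ locally uniformly. In addition, $|w_n|\geq\frac12$ at some point of the segment $r=1$. By \eqref{gradient}, a subsequence converges uniformly on compact subsets of $\Gamma(0,1)$, and the gradients converge weakly-$*$. The limit $w$ is nonzero, and satisfies $\LLL w=0$, $\|w\|_1<\infty$ and $c\equiv0$. This contradicts Step 2.
\end{proof}

\subsection{Decay of non-radiative solutions}
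From now on, $u$ satisfies the assumptions of Theorem \ref{T:rigid}. By Lemma \ref{L:rad}, $u$ is locally Lipschitz and, almost everywhere,
\begin{equation}\label{lip}
|v|+r|\nabla u|\leq C\,\EEE(t,r)^{1/2}.
\end{equation}

\begin{prop}\label{P:decay}
There exist $\eps>0$, depending only on $k$, and $b\in\RR^2$, depending only on $u$, with the following property. If $\EEE\leq\eps^2$ on $\Gamma(t_0,R)$, then for all $r\geq R$,
\begin{align}
\EEE(t_0,r)&\leq C\big(|b|^2r^{-2}+(R/r)^4\big),\label{decay}\\
\sup_{|t-t_0|\leq R}\EEE(t,R)&\leq C(r/R)^{2k+2}\,\EEE(t_0,r).\label{growth}
\end{align}
\end{prop}
\begin{proof}
\setcounter{equation}{\value{equation}}%
\step1{Reduction to a differential system}
On $\Gamma(t_0,R)$ we have $|v|+r|\nabla u|\leq C\eps$. In particular $|\nabla u|\leq2|\nabla v|$ if $\eps$ is small. By \eqref{EWM},
$$r^2\LLL v=f:=\big(r^2|u_r|^2-r^2|u_t|^2+k^2|v|^2\big)v,\qquad|f|\leq C\big(|v|+r|\nabla v|\big)^3 .$$
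Let $c$ be the coefficients of $v$, and let $x\geq x_0:=\log R$. Then $[f]_{e^x}\leq C\eps^2\|v\|_{e^x}$, and Proposition \ref{P:lin} gives, for small $\eps$,
\begin{gather}
\|v\|_{e^x}\leq C|c(x)|\leq C\eps,\label{byc}\\
\Big\|v-\sum_jc_j(x)Z_j\Big(\frac{t-t_0}{e^x},\frac r{e^x}\Big)\Big\|_{e^x}\leq C[f]_{e^x}\leq C\eps^2|c(x)|.\label{approx}
\end{gather}
Thus $|v|+r|\nabla u|\leq C|c(\log r)|$ almost everywhere on $\Gamma(t_0,R)$. By \eqref{ODE},
\begin{equation}\label{system}
|c_j'+jc_j|\leq C|c|^3,\qquad0\leq j\leq k .
\end{equation}

The Cauchy data of $Z_j$ at $t=0$ are $(P_j(0)r^{-j},P_j'(0)r^{-j-1})$. They are nonzero, since $K_jP_j=0$ and $P_j\neq0$. They are therefore linearly independent on $1<r<e$. The bound \eqref{approx} holds on the slice $t=t_0$, by the continuity of $\vec u$ in $H^1_\loc\times L^2_\loc$. For small $\eps$, we deduce
\begin{equation}\label{cbyE}
|c(x)|^2\leq C\big(\EEE(t_0,e^x)-\EEE(t_0,e^{x+1})\big).
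\end{equation}
In particular $\int_{x_0}^\infty|c|^2\leq C\eps^2$. Since $c$ is Lipschitz, $c(x)\to0$ as $x\to\infty$.

\step2{The neutral mode is negligible}
Let $M(x)=\sup_{x'\geq x}|c(x')|$ and $d=|(c_1,\dots,c_k)|$. By Step 1, $\int_x^\infty|c|^3\leq C\eps^2M(x)$. By \eqref{system}, $|c_0'|\leq C|c|^3$ and $d'\leq-d+C|c|^3$. Hence, for $x'\geq x$,
$$|c_0(x')|\leq C\eps^2M(x),\qquad d(x')\leq d(x)+C\eps^2M(x).$$
For small $\eps$ this gives $M\leq2d$. Then $d'\leq(-1+Cd^2)d$, with $\int d^2\leq C\eps^2$, so that
\begin{equation}\label{expdecay}
|c(x')|\leq Ce^{-(x'-x)}|c(x)|,\qquad x'\geq x\geq x_0 .
\end{equation}
Together with \eqref{byc}, this implies
\begin{equation}\label{Ebyc}
\EEE(t,r)\leq C|c(\log r)|^2\quad\text{on }\Gamma(t_0,R).
\end{equation}
On the other hand, \eqref{system} gives $|c|'\geq-(k+1)|c|$, whence $|c(x_0)|\leq(r/R)^{k+1}|c(\log r)|$. Combining this with \eqref{Ebyc} and \eqref{cbyE} proves \eqref{growth}.

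\step3{The tail}
By \eqref{expdecay}, the right-hand side of \eqref{system} is at most $Ce^{-3(x-x_0)}$. Integrating, we see that $b:=\lim_{x\to\infty}e^xc_1(x)$ exists and that
$$|c_1(x)-be^{-x}|+\sum_{j\neq1}|c_j(x)|\leq Ce^{-2(x-x_0)} .$$
With \eqref{Ebyc}, this gives \eqref{decay}. Finally, $[f]_{e^x}\leq CM(x)^3$, so \eqref{approx} yields
$$v(t,r)=\frac br\,P_1\Big(\frac{t-t_0}r\Big)+O\big((R/r)^2\big)\quad\text{on }\Gamma(t_0,R).$$
Thus $b\,P_1(y)=\lim_{r\to\infty}r\,v(yr,r)$ for all $|y|<1$. This shows that $b$ does not depend on $(t_0,R)$.
\end{proof}

\subsection{Growth of the outer scale}
In the rest of this section, the constants implicit in $\lesssim$ may depend on $u$. For $T\geq0$, let
$$\Lambda(T):=\min\big\{R\geq1\;:\;\EEE\leq\eps^2\text{ on }\Gamma(t_0,R)\text{ for all }|t_0|\leq T\big\}.$$
This is finite by \eqref{nonrad} and \eqref{fsp}, and nondecreasing in $T$. By \eqref{fsp}, the condition on $R$ is equivalent to $\EEE(t,R)\leq\eps^2$ for all $|t|\leq T+R$. Since $\EEE$ is continuous,
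\begin{equation}\label{attained}
\Lambda(T)>1\ \Longrightarrow\ \EEE(t,\Lambda(T))=\eps^2\ \text{ for some }t\text{ with }|t|\leq T+\Lambda(T).
\end{equation}
By \eqref{decay} with $t_0=0$, we have
\begin{equation}\label{initial}
\EEE(0,r)\lesssim\min(1,r^{-2}).
\end{equation}

\begin{lemma}\label{L:scale}
For $T\geq1$, $\Lambda(T)\lesssim T^{k/(k+1)}$.
\end{lemma}
\begin{proof}
We may assume $\Lambda=\Lambda(T)>1$. Take $t$ as in \eqref{attained}, and $t_0\in[-T,T]$ with $|t-t_0|\leq\Lambda$. Let $r=\Lambda+2T$. By \eqref{growth}, \eqref{fsp} and \eqref{initial},
$$\eps^2\leq C(r/\Lambda)^{2k+2}\,\EEE(0,r-T)\lesssim\frac{(\Lambda+2T)^{2k}}{\Lambda^{2k+2}},$$
and the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}
Fix $\beta\in(\frac k{k+1},1)$. By Lemma \ref{L:scale}, $T^{-\beta}\Lambda(T)\to0$. Choose $T_n\geq n$ at which this function is at least half of its supremum on $[n,\infty)$, and let $\Lambda_n=\Lambda(T_n)$. Then $\Lambda_n/T_n\to0$, and $\Lambda(sT_n)\leq2s^\beta\Lambda_n$ for all $s\geq1$. By \eqref{decay}, for all $s\in\RR$ and $r>0$,
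\begin{equation}\label{uniform}
\EEE(T_ns,r)\lesssim\min(1,r^{-2})+\min\Big(1,\Big(\frac{\langle s\rangle^\beta\Lambda_n}r\Big)^4\Big),\qquad\langle s\rangle:=1+|s| .
\end{equation}
Let $\phi(r)=r^2\chi(r/T_n)$ and
$$I_n(t)=\int\phi\,e\,r\,dr,\qquad J_n(t)=\int r\phi\,m\,dr,\qquad K(t)=\int|u_t|^2\,r\,dr .$$
We have $I_n\leq\int_0^{2T_n}2r\EEE\,dr$ and $|J_n|\leq\int_0^{2T_n}3r^2\EEE\,dr$. Hence \eqref{initial} and \eqref{uniform} give
\begin{equation}\label{sizes}
\begin{gathered}
I_n(0)\lesssim\log T_n,\qquad0\leq I_n(T_ns)\lesssim\log T_n+\langle s\rangle^{2\beta}\Lambda_n^2,\\
|J_n(T_ns)|\lesssim T_n+\langle s\rangle^{3\beta}\Lambda_n^3 .
\end{gathered}
\end{equation}
By \eqref{en} and \eqref{mom},
\begin{gather}
I_n'=-\int\phi'm\,dr,\qquad I_n''=2K+O\big(\EEE(t,T_n)\big),\label{LJ}\\
J_n'=-\int\phi\,\big(2|u_t|^2+|u_r|^2-V\big)\,r\,dr+O\big(T_n^2\EEE(t,T_n)\big).\label{poho}
\end{gather}
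After extraction, one of the following two cases holds.

\smallskip\noindent\emph{Case 1: $\Lambda_n^2\lesssim\log T_n$.}
Test the second identity in \eqref{LJ} against $\chi(t/T_n)$. By \eqref{uniform} and \eqref{sizes},
$$\int_{-T_n}^{T_n}K(t)\,dt\lesssim\frac{\log T_n}{T_n}+T_n\Big(\frac1{T_n^2}+\frac{\Lambda_n^4}{T_n^4}\Big)\longrightarrow0 .$$
Thus $u_t=0$, and $u\in\Sigma$ by Subsection \ref{SS:known}.

\smallskip\noindent\emph{Case 2: $\Lambda_n^2/\log T_n\to\infty$.}
We show that this is impossible. Let
$$i_n(s)=\frac{I_n(T_ns)}{\Lambda_n^2},\qquad j_n(s)=\frac{J_n(T_ns)}{T_n\Lambda_n^2}.$$
By \eqref{uniform} and \eqref{sizes}, locally uniformly in $s$,
\begin{equation}\label{errors}
j_n(s)\to0,\qquad T_n^2\Lambda_n^{-2}\,\EEE(T_ns,T_n)\to0 .
\end{equation}
The functions $i_n$ are locally bounded, and $i_n''\geq-o(1)$ on compact sets by \eqref{LJ}. After extraction they converge locally uniformly to a function $i$. By \eqref{sizes},
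\begin{equation}\label{limit}
i(0)=0,\qquad0\leq i(s)\lesssim\langle s\rangle^{2\beta}.
\end{equation}
Furthermore $i\not\equiv0$. Indeed, let $t_n$ be given by \eqref{attained} with $T=T_n$. Then $t_n/T_n$ is bounded and $I_n(t_n)\geq\Lambda_n^2(\eps^2-\EEE(t_n,T_n))$, so that $\liminf i_n(t_n/T_n)\geq\eps^2$.

Let $\xi\in\RR$. By \eqref{LJ} and Young's inequality,
$$\xi T_nI_n'\leq T_n^2K+\xi^2\int\Big(\frac{\phi'}2\Big)^2|u_r|^2\,r\,dr .$$
We have $(\phi'/2)^2=\phi$ for $r\leq T_n$, and $|u_r|^2\leq e+\frac12(2|u_t|^2+|u_r|^2-V)$. Using \eqref{LJ} and \eqref{poho}, we deduce
$$\xi T_nI_n'\leq\tfrac12T_n^2I_n''+\xi^2\big(I_n-\tfrac12J_n'\big)+C(1+\xi^2)\,T_n^2\EEE(t,T_n).$$
We divide by $\Lambda_n^2$ and let $n\to\infty$. By \eqref{errors},
\begin{equation}\label{sundman}
\forall\xi\in\RR,\qquad\xi\,i'\leq\tfrac12i''+\xi^2i\quad\text{in }\mathcal D'(\RR).
\end{equation}
This inequality is preserved if we mollify $i$ and add a positive constant. For the resulting smooth positive function $\tilde\imath$, the choice $\xi=\tilde\imath'/(2\tilde\imath)$ at each point gives $2\tilde\imath\,\tilde\imath''\geq(\tilde\imath')^2$. This means that $\sqrt{\tilde\imath}$ is convex. Hence $\sqrt i$ is convex on $\RR$. By \eqref{limit}, it grows sublinearly in both directions and vanishes at $0$. Thus $i\equiv0$, a contradiction. Theorem \ref{T:rigid} is proved.\qed

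\section{Soliton resolution and inelasticity of collisions}\label{S:res}

\subsection{Proof of Theorem \ref{T:res}}
We extend $u$ to a solution on $\RR$, as in Subsection \ref{SS:known}. Let $t_n\to T_+$ and $0<r_n\leq\tau(t_n)$. The solution
\begin{equation}\label{rescaled}
u_n(t,r):=u(t_n+r_nt,r_nr)
\end{equation}
has radiation $g_{n,\pm}=r_n^{1/2}g_\pm(t_n+r_n\cdot)$. Since $r_n\to0$ or $t_n\to\infty$, approximating $g_\pm$ in $L^2$ by continuous compactly supported functions shows that $g_{n,\pm}\to0$ in $L^1_\loc$. Thus Proposition \ref{P:compact} applies to $u_n$. If $r_n=o(\tau(t_n))$, then $g_{n,\pm}\to0$ in $L^2_\loc$, because the intervals $|\sigma-t_n|\leq Lr_n$ shrink to a point or escape to infinity. In that case $\vec u_n(0)$ converges strongly.

\step1{The radiation term}
If $T_+=\infty$, let $p=\lim_{r\to\infty}u(0,r)$ and $E^*=\frac14\|g_+\|_{L^2}^2$. If $T_+<\infty$, let $p=\lim_{r\to0}u(T_+,r)$ and $E^*=E(\vec u(T_+))$.

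Take $r_n=\tau(t_n)$ in \eqref{rescaled}. Then $u_n(-1)\to p$ in the first case, and $u_n(1)\to p$ in the second. So the stationary limit of $u_n$ is the pole $p$. By \eqref{defect}, for $\varphi\in C_c^\infty(0,\infty)$ and $t\to T_+$,
$$\int\varphi\Big(\frac r{\tau(t)}\Big)e\,r\,dr=\frac14\int\varphi\Big(\frac r{\tau(t)}\Big)\big(g_+(t-r)^2+g_-(t+r)^2\big)\,dr+o(1).$$
Let $0\leq\varphi\leq1$. If $T_+=\infty$, the right-hand side is at most $E^*+o(1)$, and $\EEE(t,2t)\leq\EEE(0,t)\to0$. If $T_+<\infty$, it tends to zero, and $\EEE(t,\tau(t))\leq E^*$ by \eqref{fsp}. In both cases $\limsup\EEE(t,\delta\tau(t))\leq E^*$ for every $\delta>0$. By a diagonal argument, there is $\rho(t)=o(\tau(t))$ such that
\begin{equation}\label{outer}
\limsup_{t\to T_+}\EEE(t,\rho(t))\leq E^*,\qquad\sup_{\rho(t)\leq r\leq\tau(t)}|u(t,r)-p|\longrightarrow0 .
\end{equation}

We claim that there is $\vec u^*$ as in the theorem, with $\frac12\|\vec u^*\|_\HHH^2=E^*$, such that
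\begin{equation}\label{exterior}
\|\vec u(t)-\vec u^*(t)\|_{\HHH(r>\rho(t))}+\|\vec u^*(t)\|_{\HHH(r<\tau(t)/2)}\longrightarrow0 .
\end{equation}
If $T_+<\infty$, we take $\vec u^*=\vec u(T_+)$. The claim follows from \eqref{outer} and the convergence of $\vec u(t)$ in $H^1_\loc\times L^2_\loc$.

Assume $T_+=\infty$. On almost every outgoing ray, $X_-$ is bounded at infinity. On such a ray $|v||\partial_+u|$ and $|v|^2/r$ are integrable by \eqref{flux}, so that $v\to0$. By \eqref{transport}, the first two components of $X_-$ have a limit $G(t-r)$. The third one is bounded by $|v||X_-|$ and tends to zero. Thus $|G|=g_+$ and, by \eqref{pointwise} and dominated convergence, $X_-(t,t-\cdot)\to(G,0)$ in $L^2_\loc(\RR)$. By \eqref{outer}, this accounts for all the energy in $\{r>\rho(t)\}$. Hence $X_--(G(t-r),0)$, $X_+$ and $r^{-1/2}v$ tend to zero in $L^2(r>\rho(t))$. The claim follows, with $v_L$ given by \eqref{Friedlander}.

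By \eqref{exterior} and the conservation of energy,
\begin{equation}\label{inner}
\int_0^{\rho(t)}e\,r\,dr\longrightarrow E(\vec u)-E^*,\qquad\int_{\rho(t)}^{\tau(t)/2}e\,r\,dr\longrightarrow0 .
\end{equation}

\step2{Bubbles along a sequence}
Let $t_n\to T_+$. Call $r_n\leq\rho(t_n)$ a bubble scale if $u(t_n,r_n\cdot)$ converges locally uniformly to a nonconstant element of $\Sigma$. Call two scales orthogonal if their ratio tends to $0$ or $\infty$. Each bubble carries the energy $2k$, so a family of pairwise orthogonal bubble scales has at most $E(\vec u)/2k$ elements.

After extraction, we can therefore choose such a family $\lambda_{1,n}\ll\dots\ll\lambda_{N,n}$ that cannot be enlarged along any further subsequence. By \eqref{outer}, $\lambda_{N,n}\ll\rho(t_n)$. Multiplying the scales by constants, we have
\begin{equation}\label{bubbles}
\big(u(t_n,\lambda_{j,n}\cdot),\lambda_{j,n}u_t(t_n,\lambda_{j,n}\cdot)\big)\longrightarrow(\iota_j\Rot_{\theta_j}Q,0)\quad\text{in }H^1_\loc\times L^2_\loc .
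\end{equation}
Define the neck region
$$\mathcal N_{n,L}:=(0,\rho(t_n))\setminus\bigcup_j[\lambda_{j,n}/L,L\lambda_{j,n}].$$
If $r_n\leq\rho(t_n)$ is orthogonal to all the $\lambda_{j,n}$, then by maximality every limit of \eqref{rescaled} is a pole. Hence
\begin{equation}\label{neck}
\lim_{L\to\infty}\limsup_{n\to\infty}\sup_{\mathcal N_{n,L}}|v(t_n)|=0 .
\end{equation}
In particular $u_3$ has a constant sign on each component of $\mathcal N_{n,L}$, for $L$ and $n$ large. The signs $\iota_j$ thus alternate, and $\iota_N$ is determined by $p$.

\step3{The number of bubbles does not depend on the sequence}
Let
$$\nu(t):=\int_0^{\tau(t)/2}\Big(|v(t,r)|-\frac12\Big)_+\frac{dr}r,\qquad\nu_0:=\int_0^\infty\Big(\sin q-\frac12\Big)_+\frac{dr}r>0 .$$
Since $u$ is regular, $v$ is continuous in time for the uniform norm, and it vanishes at $r=0$. Hence $\nu$ is continuous. By \eqref{outer}, \eqref{bubbles} and \eqref{neck}, $\nu(t_n)\to N\nu_0$ along any sequence as in Step 2. The set of limit points of $\nu$ at $T_+$ is thus a connected subset of $\nu_0\mathbb N$. It is a single point, and $N$ is the same for all sequences.

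\step4{Quantization of the energy}
We prove that $E(\vec u)-E^*=2kN$. Let
$$D:=(\partial_tu_3)^2-(\partial_ru_3)^2+u_3^2\big(|u_r|^2+V\big)+(2-u_3^2)|u_t|^2 .$$
Then $|D|\leq Ce$. Since $|\partial_ru_3|\leq|v||u_r|$, we have $D\geq e$ where $|v|\leq\frac12$. For a bubble,
$$\int_0^\infty D\,r\,dr=k\int_0^\pi(2\cos^2q-\sin^2q)\sin q\,dq=0 .$$
For $\delta\in(0,\frac14)$ and $T>0$, define
$$H(t):=\int\chi\Big(\frac r{\delta T}\Big)\big(u_3\partial_tu_3-2r\,u_t\cdot u_r\big)\,r\,dr,\qquad|H|\leq C\delta TE(\vec u).$$
We multiply the third component of \eqref{EWM} by $u_3$ and use \eqref{mom}. The origin is treated as in the proof of \eqref{mom}. This gives
$$H'=\int\chi\Big(\frac r{\delta T}\Big)D\,r\,dr+O\Big(\int_{\delta T}^{2\delta T}e\,r\,dr\Big).$$
Average this identity over the times $t<T_+$ with $T\leq\tau(t)\leq2T$. Let $T\to\infty$ if $T_+=\infty$, and $T\to0$ otherwise, and then let $\delta\to0$. In view of \eqref{inner}, we find a sequence $t_n\to T_+$ such that
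$$\limsup_{n\to\infty}\int_0^{\rho(t_n)}D(t_n,r)\,r\,dr\leq0 .$$
Apply Step 2 to this sequence. By \eqref{bubbles}, the contribution of the intervals $[\lambda_{j,n}/L,L\lambda_{j,n}]$ tends to zero as $n\to\infty$ and then $L\to\infty$. By \eqref{neck}, $D\geq e$ on $\mathcal N_{n,L}$ for $L$ and $n$ large. Hence
\begin{equation}\label{noneck}
\lim_{L\to\infty}\limsup_{n\to\infty}\int_{\mathcal N_{n,L}}e(t_n,r)\,r\,dr=0 .
\end{equation}
Together with \eqref{inner} and \eqref{bubbles}, this proves $E(\vec u)-E^*=2kN$.

\step5{Conclusion}
Let $t_n\to T_+$ be arbitrary, and extract a subsequence as in Step 2. By Steps 3 and 4, it has $N$ bubbles, and they account for all the energy in the first limit of \eqref{inner}. So \eqref{noneck} holds for this subsequence too. With \eqref{exterior} and \eqref{bubbles}, this gives \eqref{resolution} along the subsequence. Therefore the infimum over $(\lambda_j,\theta_j)_j$ of the left-hand side of \eqref{resolution} tends to zero as $t\to T_+$. Choosing almost minimizers at each time concludes the proof.\qed

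\subsection{Proof of Corollary \ref{C:inel}}
Assume that $u$ is pure at both ends. If $T_+=\infty$, then $\frac14\|g_+\|_{L^2}^2=E^*=0$. If $T_+<\infty$, then $\vec u(T_+)=(p,0)$ for a pole $p$. We extend $u$ by $p$ for $t\geq T_+$, and again $g_+=0$. Doing the same at $T_-$, we obtain a non-radiative solution on $\RR$. It is stationary by Theorem \ref{T:rigid}.

Now let $u$ be a nonstationary pure $N$-bubble at $T_-$. Its energy is $2kN$, and by the first part its radiation term at $T_+$ has positive energy. The energy identity of Theorem \ref{T:res} shows that it has at most $N-1$ bubbles at $T_+$.\qed

\end{document}
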